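\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\P{\mathbb P}
\def\I{\mathfrak i}\def\M{\mathfrak M}
\def\B{\mathcal B}\def\J{\mathcal J}\def\N{\mathcal N}\def\O{\mathcal O}
\def\ov{\overline}\def\bpar{\bar\partial}\def\one{\mathbf 1}

\begin{document}

\title{On Canonical Ghosts and the Non-Invariance\\ of Counts of Pseudoholomorphic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that signed counts of embedded $J$-holomorphic curves in $\P^n$ are not symplectic invariants if $n\ge12$ and the genus is at least~33, even for $J$ close to the standard structure~$J_0$.
Arbitrarily near every non-integrable $J$ close to $J_0$ there is a wall of real codimension one, across which a net number of four curves emerges from a ghost component.
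The ghost is a canonical curve with surjective Wahl map, and the Nijenhuis tensor determines the wall.
We also give a negative answer to Zinger's formulation of a question of Ruan and Tian: embedded genus-$g$ $J$-holomorphic curves in $\P^3$ can converge to an algebraic curve of arithmetic genus at most~$8g^{7/8}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The most direct way to count curves in a symplectic manifold is to fix a generic almost complex structure and to count the embedded pseudoholomorphic curves with signs.
Gromov-Witten invariants differ from such counts because of multiple covers and of {\it ghosts}, i.e.~connected subcurves on which a stable map is constant.
Whether the direct counts are themselves invariants depends on which stable maps are limits of smooth curves.

Let $\J$ be the space of smooth almost complex structures on $\P^n$ tamed by the Fubini-Study form, with the $C^\infty$ topology. Put
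$$k=(n+1)d-(n-3)(g-1),$$
and let $\Lambda_1,\ldots,\Lambda_k\subset\P^n$ be linear subspaces of complex codimension two.
We denote by $\M^*(J)$ the space of simple degree-$d$ $J$-holomorphic maps from smooth genus-$g$ curves with $k$ marked points that send the $j$-th point into~$\Lambda_j$.
If $n\ge3$ and $J$ is generic, $\M^*(J)$ is an oriented zero-dimensional manifold consisting of embeddings.
This remains so if $J$ is prescribed on a small closed ball $U$ and is generic elsewhere, since every closed curve leaves~$U$.

For $g=0$, the signed cardinality of $\M^*(J)$ is a Gromov-Witten invariant~\cite{RT}.
For $g=1$ and $J$ close to $J_0$, it is independent of $J$ by Zinger's sharp compactness theorem~\cite{Z2}; the corresponding statement for euler classes of cones is Theorem~1.2 of~\cite{Z1}.
Niu~\cite{N} extended the compactness theorem to genus two.
In real dimension six, the counts in Fano classes are invariants in every genus~\cite{Z3,DW}, and ghosts do not form in generic one-parameter families.
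Ekholm and Shende~\cite{ES} call this {\it ghost bubble censorship}.
Xu~\cite{X} has defined reduced invariants in all genera and dimensions by abstract perturbations, which avoid the question of what happens to the actual curves.
We show that the actual curves do not give invariants.

\begin{thm}\label{count_thm}
Let $n\ge12$ and $g\ge33$, and let $d$ be sufficiently large.
Every neighborhood of $J_0$ contains a structure $J_*$ for which there are linear subspaces $\Lambda_1,\ldots,\Lambda_k$ and a small closed ball $U\subset\P^n$ with the following property.
No neighborhood of $J_*$ in
$$\J_U=\{J\in\J: J|_U=J_*|_U\}$$
has a residual subset on which $\M^*(J)$ is finite and of constant signed cardinality.
\end{thm}

Counts of embedded curves are known to jump through bifurcation from multiple covers~\cite{BS}.
No multiple cover is involved here, since the limiting curve is reduced and irreducible.

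The compactness theorems in genus one and two were motivated by a question from \cite[p.~276]{RT}, which is Question~1 in~\cite{Z4}.
It asks for a natural compact space of $J$-holomorphic maps that contains all maps from smooth genus-$g$ domains and in which the images have arithmetic genus at least~$g$.
Zinger~\cite{Z4} notes indications in~\cite{N} that the answer may be negative for $g>2$ and targets of large dimension.
We show that it is negative already for $\P^3$, by an arbitrarily large factor.

\begin{thm}\label{genus_thm}
For arbitrarily large $g$, there exist $J\in\J$ on $\P^3$ arbitrarily close to $J_0$, an irreducible algebraic curve $C\subset\P^3$ along which $J-J_0$ vanishes to infinite order, and embedded connected genus-$g$ $J$-holomorphic curves converging to $C$ with multiplicity one, such that
$$p_a(C)\le 8g^{7/8}.$$
\end{thm}

Any compactification on which the image of a map varies continuously must therefore contain a map with image~$C$.

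\subsection{General Approach}

The first obstruction to smoothing a ghost is linear in the gluing parameters and in the derivatives of the map at the nodes.
It goes back to~\cite{Z2}, appears in all genera in~\cite{DW,ES}, and is treated algebraically in~\cite{RS}.
It does not see the Nijenhuis tensor.

Suppose a ghost $E$ is attached along the zeros of a holomorphic differential~$\omega_0$.
The nearby smooth curves then look like a copy of the affine canonical curve, scaled by a small $\lambda\in\C$.
In the directions normal to its span, the first obstruction vanishes on $\omega_0$, and the next term has the form
$$\lambda^2\mathbf a+\bar\lambda^2\mathbf n.$$
Here $\mathbf a$ depends on the second derivatives of the map at the nodes, and $\mathbf n$ is a period of the Nijenhuis tensor over~$E$.
If $\mathbf n\ne0$, the limit of smooth curves remembers the phase of~$\lambda^4$.

For this to affect a count of curves, the ghost must also be determined by the image of the limit.
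Otherwise the limits occur in positive-dimensional families with a common image, and generic constraints miss them.
Both requirements follow from the surjectivity of the Wahl map of~$E$.
It forces $\mathbf n\neq0$, and it makes $E$ rigid relative to its hyperplane section.

The equation $c=\lambda+\epsilon\bar\lambda^2/\lambda^2$, with $\lambda\neq0$, is a useful picture, though we do not rely on it.
Its solutions have signed number one if $|c|>\epsilon$ and five if $|c|<\epsilon$.

\subsection{Main Result}

Theorem~\ref{count_thm} is deduced from the following wall-crossing theorem, in which $J$ varies in an open subset of~$\J$.
Neighborhoods of a stable map are taken in the $C^0$ topology on continuous stable maps, and so do not depend on~$J$.

\begin{thm}\label{main_thm}
Let $n,g,d$ be as in Theorem~\ref{count_thm}, and let $J^\circ$ be non-integrable and sufficiently close to~$J_0$.
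There exist linear subspaces $\Lambda_1,\ldots,\Lambda_k$, a structure $J_*$ arbitrarily close to $J^\circ$, a $J_*$-holomorphic stable map~$b$, neighborhoods $V$ of $b$ and $\O$ of $J_*$, and a $C^1$ function $\ell:\O\to\R$ with $\ell(J_*)=0$ and $d_{J_*}\ell\ne0$, such that
\begin{enumerate}
\item[(1)] the spaces $\M^*(J)\cap V$ form a proper family over $\O-\ell^{-1}(0)$;
\item[(2)] their signed cardinality depends only on the sign of $\ell(J)$, and its two values differ by~$4$;
\item[(3)] over every path in $\O$ along which $\ell$ changes sign, some sequence of these curves converges to a stable map consisting of a simple immersion and a ghost of genus~$12$.
\end{enumerate}
If $J^\circ$ is compatible with the Fubini-Study form, $J_*$ can be chosen compatible, and there are compatible structures on both sides of the wall.
\end{thm}

{\it Remark:} We do not prove that $\M^*(J)$ is finite for generic~$J$.
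The ball $U$ in Theorem~\ref{count_thm} serves to exclude other ghosts whose contributions might cancel the jump.
We do not determine the smallest $n\ge4$ for which censorship fails.

Section~\ref{prelim_sec} describes the ghost and the wall.
In Section~\ref{main_sec}, we deduce Theorems~\ref{main_thm} and~\ref{count_thm} from the expansion of the obstruction in Proposition~\ref{exp_prp}, which is proved in Section~\ref{est_sec}.
Theorem~\ref{genus_thm} is proved in Section~\ref{genus_sec} by a separate construction.

\section{Preliminaries}\label{prelim_sec}

\subsection{Notation: Canonical Curves}\label{canon_subs}

Put $h=12$, $r=h-1$, and $m=2r$.
Let $E\subset\P^r$ be a general canonical curve of genus~$h$, with ideal sheaf $\mathcal I$ and normal bundle~$\N$.
We use the following results.
\begin{enumerate}
\item[(C1)] The Wahl map $\Lambda^2H^0(K_E)\to H^0(K_E^3)$, $\omega\wedge\omega'\mapsto\omega\,d\omega'-\omega'd\omega$, is surjective~\cite{CHM}.
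Equivalently, $h^0(\N(-1))=h$; see~\cite{W,CDS}.
\item[(C2)] The curve $E$ is projectively normal and its ideal is generated by quadrics~\cite{ACGH}.
Furthermore, $H^1(\mathcal I^2(3))=0$; this holds for every canonical curve of genus at least 11 and Clifford index at least~3 by~\cite{ABS}.
\end{enumerate}
Fix a general basis $\omega_0,\ldots,\omega_r$ of $H^0(K_E)$, and let $x_1,\ldots,x_m$ be the zeros of~$\omega_0$. The map
$$F=(F_1,\ldots,F_r)=(\omega_1/\omega_0,\ldots,\omega_r/\omega_0)$$
embeds $E-\{x_1,\ldots,x_m\}$ as an affine curve $E^\circ$ in $\C^r$, whose coordinates we call $y=(y_1,\ldots,y_r)$.
In the local coordinate $\zeta_i=1/F_1$ at $x_i$, we have $F=\phi_i/\zeta_i+O(1)$.
Any $r$ of the vectors $\phi_i$ are linearly independent, by the general position theorem~\cite{ACGH}.

Let $\Gamma=\bigcup_i\C\phi_i$.
By~(C2), the ideal of $\Gamma$ is generated by quadrics, and its coordinate ring is free over $\C[y_1]$ on monomials $\mu_1,\ldots,\mu_m$ in $y_2,\ldots,y_r$.
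The numbers of these monomials of degrees $0,1,2,3$ are $1,r-1,r-1,1$. Thus,
\begin{equation}\label{mono_e}
\sum_a\deg\mu_a=3r,\qquad \det\big(\mu_a(\phi_i)\big)\ne0.
\end{equation}
Sections of $\N(-1)$ are the normal vector fields along $E^\circ$ that are bounded at infinity.
By~(C1), they are spanned by the infinitesimal translations and the infinitesimal dilation of~$\C^r$.

\begin{lmm}\label{period_lmm}
The element $\displaystyle\beta=\frac1{2\pi\I}\int_E\ov{F\wedge dF}\wedge\omega_0$ of $\Lambda^2\C^r$ is nonzero.
\end{lmm}

The form $F\wedge dF$ has at most a double pole at $x_i$, where $\omega_0$ vanishes. So the integral converges absolutely.
By~(C1), $\omega_0^3$ is in the image of the Wahl map. Dividing by $\omega_0^2$ gives
$$\omega_0=\sum_{a<b}c_{ab}(F_adF_b-F_bdF_a)+df,$$
where $f$ is a linear combination of the~$F_a$.
Since $\bar f\omega_0$ is bounded, $\int d\bar f\wedge\omega_0=0$ by Stokes' theorem.
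If $\beta$ were zero, we would obtain $\int\bar\omega_0\wedge\omega_0=0$, which is absurd.

The next lemma is a variant of the standard non-extendability argument; compare~\cite{W,CDS}.

\begin{lmm}\label{rigid_lmm}
Let $E'\subset\C^r$ be an algebraic curve whose closure meets the hyperplane at infinity transversely, exactly at the points~$[\phi_i]$.
Suppose every quadratic form $f$ vanishing on $\Gamma$ agrees on $E'$ with a polynomial of degree at most one.
Then $E'$ is a translate of $\Gamma$ or of a dilate of~$E^\circ$.
\end{lmm}

The $i$-th end of $E'$ is a graph $y=\phi_iy_1+\psi_i+\delta_i/y_1+\ldots$.
If $f+l_f+c_f=0$ on $E'$, with $l_f$ linear and $c_f$ constant, then
\begin{equation}\label{ends_e}
d_{\phi_i}f(\psi_i)=-l_f(\phi_i),\qquad
d_{\phi_i}f(\delta_i)=-c_f-l_f(\psi_i)-f(\psi_i).
\end{equation}
Identify $\bigoplus_i\C^r/\C\phi_i$ with the restriction of $\N(-1)$ to the points~$x_i$.
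Let $T$ be the subspace of tuples $(\psi_i)$ such that, for each $f$, the numbers $d_{\phi_i}f(\psi_i)$ are the values of a linear form at the~$\phi_i$.

The obstruction to extending an element of $T$ to a section of $\N(-1)$ lies in $H^1(\N(-2))=H^0(\N^*(3))^*$.
By~(C2), $H^0(\N^*(3))$ is spanned by the sections $\omega\,d\tilde f$, with $\omega\in H^0(K_E)$ and $\tilde f$ a quadric containing~$E$.
The obstruction evaluated on such a section is the sum of the residues of $\omega\omega'/\omega_0$ for some $\omega'\in H^0(K_E)$, and so is zero.
Thus, $T$ is spanned by the constant tuples and the tuple belonging to~$E^\circ$.

After a translation, $E'$ therefore has the same $\psi_i$ as a curve $E''$ that is either $\Gamma$ or a dilate of~$E^\circ$.
By~\eqref{ends_e}, the two curves have the same forms~$l_f$.
If $\Delta_i$ is the difference of their vectors $\delta_i$, then $d_{\phi_i}f(\Delta_i)$ is the difference of their constants $-c_f$, for all~$i$.

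Suppose this difference is nonzero for some~$f$. Then $\Delta_i\notin\C\phi_i$ for all $i$, and
$l\mapsto(l(\phi_i)\Delta_i)_i$ embeds $(\C^r)^*$ into~$T$.
Since $\dim T\le r+1$, the image contains an $(r-1)$-dimensional space of constant tuples.
Each of these constants lies in the plane spanned by $\phi_1$ and $\Delta_1$, a contradiction.
Hence $E'$ satisfies the quadratic equations that define~$E''$. As the degrees agree, $E'=E''$.

\subsection{Notation: Maps with a Canonical Ghost}\label{maps_subs}

In a chart centered at $p\in\P^n$ with $J(0)=\I$, the Cauchy-Riemann equation reads
$$\bpar u=Q(u)\ov{\partial u},$$
where $Q$ is a matrix-valued function with $Q(0)=0$.
A quadratic change of coordinates removes from the linear part of $Q(w)\bar\xi$ the terms of type $w\bar\xi$ and the symmetric terms of type~$\bar w\bar\xi$. We are left with
\begin{equation}\label{normal_e}
Q(w)\bar\xi=N(\bar w\wedge\bar\xi)+O(|w|^2|\xi|),\qquad N:\Lambda^2\C^n\to\C^n,
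\end{equation}
where $N$ is a nonzero multiple of the Nijenhuis tensor at~$p$.
Starting from a fixed affine chart, we choose these {\it normal charts} to depend smoothly on~$(J,p)$.
By~\eqref{normal_e}, a $J$-holomorphic disk through $p$ has the form $vz+az^2+O(|z|^3)$ in the normal chart.

Fix a general curve $\Sigma$ of genus $g-3r$, with points $q_1,\ldots,q_m$ and local coordinates $z_i$ at them.
Take $d$ so large that $H^1(u^*T\P^n(-3\sum q_i))=0$ for every degree-$d$ holomorphic map $u:\Sigma\to\P^n$.
We also require that there be an immersion $u_0$ of degree~$d$ that is injective except for $u_0(q_i)=p$ and has 2-jets $(\phi_i,0)z_i$ in $\C^r\times\C^{n-r}$.
By the implicit function theorem, the values $u(q_i)$ and the coefficients $v_i,a_i$ at $q_i$ can be varied freely among the $J$-holomorphic maps $u$ near~$u_0$, if $J$ is close to~$J_0$.
By unitary symmetry, the required closeness does not depend on~$p$.

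Attaching $x_i$ to $q_i$ for all $i$, and mapping $E$ to $p$, we obtain a stable map of genus $(g-3r)+h+m-1=g$.
Let $\B_J$ be the manifold of nearby $J$-holomorphic stable maps of the same topological type. It has real dimension $2(k+hn-m)$.
We extend the coordinates $\zeta_i,z_i$, a further point $x_0\in E$, and the basis $\omega_a$ smoothly over the nearby domains.
We do this so that $\omega_0$ always vanishes at $x_{r+1},\ldots,x_m$, and write
$$\omega_0=\big(\gamma_i+\gamma_i'\zeta_i+O(\zeta_i^2)\big)d\zeta_i.$$
Thus, $\gamma_i=0$ for $i>r$, and $\gamma_i'\ne0$ for all $i$.

The nodes are smoothed by $z_i\zeta_i=t_i$. Let
$$\tau=\Big(\frac1m\sum_i|t_i|^2\Big)^{1/2},\qquad S=\{t\in\C^m:\tau=1\},\qquad\one=(1,\ldots,1)\in S.$$
For a homomorphism $\kappa:H^0(K_E)\to\C^n$, we denote by $\kappa''$ the last $n-r$ coordinates of $\kappa(\omega_0)$ and by $\kappa'$ all the remaining coordinates of the vectors~$\kappa(\omega_a)$.
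The first obstruction at $b'\in\B_J$ is the homomorphism
$$\alpha(b',t):\omega\mapsto\sum_it_i\,\frac{\omega}{d\zeta_i}(x_i)\,v_i.$$
It vanishes if and only if there is a meromorphic map $F_t:E\to\C^n$ with principal parts $t_iv_i/\zeta_i$. We normalize it by $F_t(x_0)=0$.

Let $P\subset\C^n$ be the span of $v_1,\ldots,v_r$.
It is close to $\C^r\times0$, and we denote by $\pi_P:\C^n\to\C^{n-r}$ the projection along~it.
Since $\alpha(\omega_0)=\sum_{i\le r}t_i\gamma_iv_i$ lies in $P$, the equation $\alpha'=0$ implies $\alpha=0$ and $t_i\gamma_i=0$.
We put
$$Z_J=\{(b',t)\in\B_J\times S:\alpha'(b',t)=0\}.$$

\subsection{The Structure of the Wall}\label{wall_subs}

Suppose $b\in\B_J$ has the ghost of Subsection~\ref{canon_subs} and $v_i=A\phi_i$, where $A:\C^r\to\C^n$ is close to the standard inclusion.
Then $(b,\one)\in Z_J$, with $F_{\one}=AF+\textnormal{const}$.
If $(b,t)\in Z_J$, the components of $F_t$ are combinations of $1,F_1,\ldots,F_r$.
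So some linear map sends $\phi_i$ to $t_i\phi_i$ for all~$i$, and general position gives $t\in\C\one$.

After shrinking $\B_J$ around $b$, we may thus assume that $t_i\ne0$ and $\gamma_i=0$ for all $i$ on~$Z_J$.
We define $\Theta:Z_J\to\C^{n-r}$ by
\begin{equation}\label{theta_e}
\Theta(b',t)=\pi_P\bigg(\sum_it_i^2\gamma_i'a_i+\frac1{2\pi\I}\int_EN\big(\ov{F_t\wedge dF_t}\big)\wedge\omega_0\bigg),
\end{equation}
and put $W_J=\Theta^{-1}(0)$.
As in the proof of Lemma~\ref{period_lmm}, the integral converges and does not change if a constant is added to~$F_t$. Therefore,
\begin{equation}\label{phase_e}
\Theta(b,\lambda\one)=\lambda^2\mathbf a+\bar\lambda^2\mathbf n,\qquad
\mathbf a=\pi_P\Big(\sum_i\gamma_i'a_i\Big),\quad \mathbf n=\pi_PN(\bar A\beta).
\end{equation}

\begin{lmm}\label{wall_lmm}
If $J$ is non-integrable and close to $J_0$, then $b$ can be chosen so that $\mathbf a=-\mathbf n\ne0$. For every such~$b$,
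\begin{enumerate}
\item[(1)] the points of $W_J$ over $b$ are $(b,\I^j\one)$ with $j=0,1,2,3$;
\item[(2)] near these points, $W_J$ is cut out transversely by $\alpha'$ and $\Theta$, and has real dimension $2k-1$;
\item[(3)] the map sending a tangent vector to $W_J$ at $(b,\one)$ to the normal variation of $u:\Sigma\to\P^n$ is injective.
\end{enumerate}
\end{lmm}

Choose $p$ at which $N\ne0$.
Since $\beta\ne0$ and $\Lambda^2\C^n$ is an irreducible representation of $GL_n$, we have $N(A'\beta)\ne0$ for some $A':\C^r\to\C^n$.
As $r<n$, the wedge product of $N(A'\beta)$ with the columns of $A$ is a nonzero polynomial in $(A,A')$.
It cannot vanish on an open subset of the totally real subspace $A'=\bar A$.
So $\mathbf n\ne0$ for some $A$ arbitrarily near the standard inclusion.
Since $\mathbf n$ is small, we can choose small $a_i$ with $\mathbf a=-\mathbf n$.
Claim~(1) now follows from~\eqref{phase_e}.

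Varying the $v_i$ changes $\alpha(\omega_1),\ldots,\alpha(\omega_r)$ arbitrarily and leaves $\alpha(\omega_0)=0$.
Moving $x_1,\ldots,x_r$ changes $\gamma_1,\ldots,\gamma_r$ arbitrarily.
Varying the $a_i$ changes $\Theta$ arbitrarily and fixes~$\alpha$. This proves~(2).

Consider a path in $W_J$ through $(b,\one)$ with zero normal variation.
Since $u$ is an immersion, the unmarked map $u$ is stationary to first order.
So are the points $q_i$, because their images coincide and the branches have distinct tangent lines.
The first $r$ components of $F_t$ then give a deformation of the canonical embedding with stationary points at infinity, i.e.~a section of $\N(-1)$.
This section comes from a translation and a dilation.
Hence $(E,x_1,\ldots,x_m)$ is stationary, and $\dot t=c\one$ with $c\in\I\R$.
By~\eqref{phase_e}, $0=\dot\Theta=-4c\,\mathbf n$. So $c=0$, which proves~(3).

We next choose the constraints. Let $C=u(\Sigma)$.
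Suppose $\Lambda_j=\{f_j=f_j'=0\}$ meets $C$ at a single point, which is a smooth point of $C$, and $f_j|_C$ has a nondegenerate zero there.
For a pseudoholomorphic map $u'$ near $b$, let $G_j(u')$ be the value of $f_j'\circ u'$ at the nearby zero of $f_j\circ u'$.
Then $u'$ meets all the $\Lambda_j$ if and only if
$$G(u')=(G_1(u'),\ldots,G_k(u'))=0.$$

\begin{lmm}\label{constr_lmm}
The subspaces $\Lambda_j$ can be chosen so that $G(b)=0$ and $G:W_J\to\C^k$ is an immersion at $(b,\one)$.
\end{lmm}

By Lemma~\ref{wall_lmm}, the tangent space of $W_J$ is a $(2k-1)$-dimensional space of normal fields solving a real-linear Cauchy-Riemann equation.
If two such fields satisfy $\xi_2=f\xi_1\neq0$ on an open set, with $f$ real, then $\bpar f=0$.
In this case $f$ is constant, and the fields are proportional by unique continuation.
Thus, any subspace of dimension at least two contains two fields that are independent over $\R$ at a general point of~$C$.

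Together with the tangent plane of $C$, these two values span a real four-dimensional subspace of~$\C^n$.
Any such subspace is linearly equivalent to $\C^a\oplus\R^{4-2a}$, and so is complementary to a general complex subspace of codimension two.
Taking $\Lambda_j$ to be such a subspace through this point lowers the dimension of the common kernel of the $dG_j$ by two.
After $k-1$ steps one field remains, and we choose $\Lambda_k$ so that $dG_k$ does not vanish on~it.

\section{Proofs of Theorems~\ref{main_thm} and~\ref{count_thm}}\label{main_sec}

\subsection{The Local Count}\label{local_subs}

Choose $(0,1)$-forms $\eta_0,\ldots,\eta_r$ on $E$ that are supported away from the points $x_i$, represent a basis of $H^1(E,\O_E)$, and vary smoothly with the domain.
For constant vector fields $e=(e_0,\ldots,e_r)$ in the affine chart, consider the equation
\begin{equation}\label{thick_e}
\bpar_Ju=\sum_a\eta_a\otimes_Je_a
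\end{equation}
on the nodal and smoothed domains near~$b$.
In the normal chart centered at $u(x_0)$, it reads $\bpar u-Q(u)\ov{\partial u}=\hat e$, with $\hat e$ supported on the ghost. We define
$$\kappa(\omega)=-\frac1{2\pi\I}\int_E\hat e\wedge\omega,\qquad\omega\in H^0(K_E).$$
The homomorphism $\kappa$ is obtained from $e$ by an invertible linear map that depends continuously on~$u$.
So a solution is $J$-holomorphic if and only if $\kappa=0$.

Equation~\eqref{thick_e} is regular at $b$, and its nearby solutions with $t=0$ are the elements of~$\B_J$.
By the gluing theorem \cite[Appendix~B]{P}, the space of all nearby solutions is homeomorphic to a neighborhood of $(b,0)$ in $\B_J\times\C^m$, with the second factor recording~$t$.
The following proposition is proved in Section~\ref{est_sec}.

\begin{prp}\label{exp_prp}
Suppose $J_\nu\to J$ and $(u_\nu,e_\nu)$ are solutions of~\eqref{thick_e} for $J_\nu$, with gluing parameters $t_\nu\ne0$.
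Suppose $u_\nu\to b'\in\B_J$, $e_\nu\to0$, and $t_\nu/\tau_\nu\to\hat t$. Then
$$\kappa_\nu/\tau_\nu\longrightarrow\alpha(b',\hat t).$$
If $\kappa_\nu'=0$ for all $\nu$, then $(b',\hat t)\in Z_J$ and
$$\kappa_\nu''/\tau_\nu^2\longrightarrow\Theta(b',\hat t).$$
\end{prp}

Apply Lemmas~\ref{wall_lmm} and~\ref{constr_lmm} to $J^\circ$, and fix a small closed ball $U$ around~$p$.
Let $J_*$ be a generic small perturbation of $J^\circ$ that agrees with it on $U$ and to infinite order along~$C$.
This does not affect the conclusions of the two lemmas.
A simple degree-$d$ curve of genus $g$ is not contained in $C\cup U$.
So, by the usual transversality argument \cite[Chapter~3]{MS}, $\M^*(J_*)$ is regular and hence countable.
If $J^\circ$ is compatible, the perturbation can be taken compatible.

Choose $c_0\in\C^k$ transverse to the hypersurface $G(W_{J_*})$ at the origin.
For $J$ near $J_*$, the space $W_J$ consists near $b$ of four sheets, which are permuted by $t\mapsto\I t$ and have the same image under~$G$.
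This image meets the line $\R c_0$ at a unique point near~$0$, which we write as $-\ell(J)c_0$.
The function $\ell$ is $C^1$ by the implicit function theorem.

By Proposition~\ref{exp_prp}, every pseudoholomorphic map near $b$ either lies in $\B_J$ or has $t/\tau$ close to $\C\one$.
In the second case, its domain is smooth and it is simple.
Furthermore, an element of $\B_J$ that is a limit of maps of the second kind lies in the projection of~$W_J$.

Let $V$ be a small metric ball around $b$ whose boundary misses the countable set $\M^*(J_*)$.
For $J$ near $J_*$ and $|s|\le\sigma$ with $\sigma$ small, let $Y(J,s)$ be the set of $J$-holomorphic maps in $\ov V$ with smooth domain and $G=sc_0$.
By the previous paragraph and Gromov compactness, these sets miss $\partial V$ and form a proper family over the region $s\ne-\ell(J)$.
Their signed cardinality $\#_V(J,s)$ is locally constant there.
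If $\O$ is a small connected neighborhood of $J_*$, it follows that
$$\#_V(J,0)=\#_V(J_*,\pm\sigma)\qquad\text{whenever}\quad\pm\ell(J)>0.$$
This gives~(1) and the first part of~(2) in Theorem~\ref{main_thm}.

We now compute the jump, with $J=J_*$.
On the connected manifold of solutions of~\eqref{thick_e} with all $t_i\ne0$, multiplied by the interval $[-\sigma,\sigma]$, consider the map
$$\Psi=\big(\kappa'/\tau,\ \kappa''/\tau^2,\ G-sc_0\big).$$
The degree of its restriction to the part of $\{s=\pm\sigma\}$ over $V$ is $\#_V(J_*,\pm\sigma)$, up to a common sign.
A sequence of zeros of $\Psi$ over $V$ with $\tau\to0$ has $(b',t/\tau,s)$ accumulating only at the four points $(b,\I^j\one,0)$.
Apply the cobordism invariance of degree to the region $\tau\ge\tau_1$.
For small $\tau_1$, it shows that the jump is, up to sign, the sum of the degrees of $\Psi|_{\tau=\tau_1}$ on fixed small neighborhoods of these four points in $\B_{J_*}\times S\times\R$.

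Extend $\Theta$ smoothly from $Z_{J_*}$ to these neighborhoods.
By Lemmas~\ref{wall_lmm} and~\ref{constr_lmm}, the map
$$\Psi_0=(\alpha',\ \Theta,\ G-sc_0)$$
has a single nondegenerate zero in each of them.
Deform $\Psi|_{\tau=\tau_1}$ to $\Psi_0$ linearly, first in the middle component and then in the other two.
A zero of the first homotopy satisfies $\kappa'=0$.
So, by Proposition~\ref{exp_prp}, boundary zeros of either homotopy for a sequence $\tau_1\to0$ would converge to a boundary zero of~$\Psi_0$.
Thus, the degrees of $\Psi|_{\tau=\tau_1}$ and $\Psi_0$ agree for small~$\tau_1$.

The rotation $t\mapsto\I t$ preserves the orientation of the domain.
It multiplies $\alpha'$ by $\I$ and $\Theta$ by $-1$, and it fixes~$G$.
These operations preserve the orientation of the target.
The four zeros therefore have the same sign, and the jump is~$\pm4$.
This proves~(2).
If (3) failed, the solutions over the path would form a compact family and the two counts would agree.

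It remains to check that $d\ell\ne0$. We prove a stronger statement.

\begin{lmm}\label{move_lmm}
If $B$ is a small ball centered at a point of $C$ outside $U$ and the~$\Lambda_j$, there is a variation $Y$ of $J_*$ supported in $B$ with $d\ell(Y)=1$.
It can be taken tangent to the compatible structures if $J_*$ is compatible.
\end{lmm}

Let $D$ be the linearized operator of $u:\Sigma\to\P^n$, and let $\Delta\subset u^{-1}(B)$ be a disk.
Restrict $D$ to the sections that vanish to third order at the $q_i$ and vanish at the preimages of the~$\Lambda_j$.
After dividing by a holomorphic section with these zeros, this is a Cauchy-Riemann operator with a bounded term of order zero.
An element of its cokernel that vanishes on $\Delta$ is zero, by the similarity principle.
So the operator is surjective modulo forms supported in~$\Delta$.

Start with cut-off local solutions having prescribed values at the preimages of the~$\Lambda_j$, and correct them by this surjectivity.
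We obtain a section $\xi$ with vanishing 2-jets at the $q_i$, with $dG(\xi)=-c_0$, and with $D\xi$ supported in~$\Delta$.
Since $u$ embeds $\Delta$, there is a variation $Y$ supported in $B$, compatible if required, such that $D\xi+\frac12Y\circ du\circ j=0$; see \cite[Section~3.2]{MS}.
The pair $(Y,\xi)$, with the domain and $t$ fixed, is tangent to the family of spaces~$W_J$.
Hence $d\ell(Y)=1$. The proof of Theorem~\ref{main_thm} is complete.

\subsection{The Global Count}

We now make a special choice of~$J^\circ$.
By Lemma~\ref{period_lmm}, there is a skew form $\vartheta$ on $\C^r$ with $\vartheta(\beta)\ne0$.
Let $\chi$ be a cutoff function on the affine chart that equals $1$ near~$U$, let $\mathbf e_n$ be the last basis vector of $\C^n$, and let $y:\C^n\to\C^r$ be the projection. Define $J^\circ$ by
$$Q(w)\bar\xi=\epsilon\,\chi(w)\,\vartheta\big(\ov{y(w)},\ov{y(\xi)}\big)\,\mathbf e_n,$$
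with $\epsilon>0$ small.
The projection $y$ is $J^\circ$-holomorphic, and the affine chart is normal at $p=0$.
We can take $A$ to be the standard inclusion in Lemma~\ref{wall_lmm}.
Let $b$, $C$, $J_*$, and $V$ be as in the previous subsection.

\begin{prp}\label{unique_prp}
Suppose $J_\nu\in\J_U$ converge to $J_*$, and $u_\nu$ are degree-$d$ $J_\nu$-holomorphic maps from smooth genus-$g$ curves.
If the $u_\nu$ converge to a stable map whose image contains~$C$, this stable map is~$b$.
\end{prp}

For degree reasons, the images converge to $C$ with multiplicity one.
Their mean curvatures are uniformly bounded.
By Allard's theorem~\cite{Al}, the convergence is smooth away from~$p$; compare also~\cite{DW,ES}.

Fix a small $\rho>0$, and let $\Sigma_\nu^0$ be the part of the domain mapped near $p$ with $|y_1|<\rho$.
The functions $y_a$ are holomorphic on $\Sigma_\nu^0$, and $y_1$ is a branched cover of the disk of degree~$m$.
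The rest of the domain is diffeomorphic to $\Sigma$ minus $m$ disks.
So $\Sigma_\nu^0$ has Euler characteristic $m-6r$, and $y_1$ has total ramification~$6r$.

{\it A basis of functions.}
The square of the determinant of the values of $\mu_1,\ldots,\mu_m$ on a fiber of $y_1$ is a holomorphic function on the disk.
By~\eqref{mono_e}, these functions converge to a nowhere vanishing multiple of $y_1^{6r}$, and so have $6r$ zeros.
The discriminant of the cover divides them and also has $6r$ zeros.
Hence $\mu_1,\ldots,\mu_m$ is a basis of the holomorphic functions on $\Sigma_\nu^0$ over those on the disk.
The same argument applies after translating $y$ by any sequence tending to~$0$.

{\it The scale.}
Choose $K$ so that $|y|\le\frac12K|y_1|$ on the part of $C$ in question.
Let $\tau_\nu$ be the least number such that
$$|y-y^\nu|\le K\big(|y_1-y_1^\nu|+\tau_\nu\big)\qquad\text{on }\Sigma^0_\nu$$
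for some center $y^\nu$ near~$0$.
Then $\tau_\nu\to0$ and $y^\nu\to0$, and we translate so that $y^\nu=0$.
If $\tau_\nu$ were zero, $y_2/y_1$ would be holomorphic, contrary to the basis property.
A subsequence of the curves $y(\Sigma_\nu^0)/\tau_\nu$ converges to an algebraic cycle $E'\subset\C^r$ of degree~$m$.

Let $f$ be a homogeneous polynomial of degree~$j$.
The $j$-th Taylor coefficient of the sum of $f$ over the fibers of $y_1$ is unchanged by rescaling, and it converges to $\sum_if(\phi_i)$.
It follows that $E'$ meets the hyperplane at infinity exactly in the points $[\phi_i]$, each with multiplicity one.

Now let $f$ be a quadratic form vanishing on~$\Gamma$.
On each rescaled curve, write $f=\sum_ac_a(y_1)\mu_a$.
By Cramer's rule and~\eqref{mono_e}, the $c_a$ converge on large circles.
By the maximum principle, they converge to entire functions.
Since $f=O(|y_1|)$ on $E'$, Cramer's rule also shows that these limits are $O(|y_1|^{1-\deg\mu_a})$.
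Thus, $f$ agrees on $E'$ with a polynomial of degree at most one, and Lemma~\ref{rigid_lmm} applies.

{\it The limit is not a cone.}
Suppose $E'=\Gamma+y^*$.
The maximum of $|y|/|y_1|$ over a fiber is subharmonic on the annulus $R\tau_\nu\le|y_1|\le\rho$.
For large $R$ and $\nu$, it is at most $\frac34K$ on the boundary circles, and so on the whole annulus.
On $|y_1|\le R\tau_\nu$, the curve is within $o(\tau_\nu)$ of $\Gamma+\tau_\nu y^*$.
The center $\tau_\nu y^*$ therefore gives the scale $o(\tau_\nu)$, contrary to the minimality of~$\tau_\nu$.

So $E'$ is a translate of a dilate of $E^\circ$, and the rescaled curves converge to it smoothly on compact sets.
A large compact part of $E^\circ$ already carries ramification~$6r$.
The remainder of $\Sigma_\nu^0$ thus consists of $m$ long unbranched annuli.
The constant Laurent coefficient of $y/y_1$ is the same at the two ends of each annulus.
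Hence the annulus leaving $E$ at $x_i$ ends on the branch of $C$ tangent to~$\phi_i$.
The limit is~$b$, as claimed.

We now deduce Theorem~\ref{count_thm}.
An alternating sum will remove the curves that lie outside~$V$.

Choose distinct points $o_1,o_2,\ldots$ in a compact part of $C$ disjoint from $U$ and the~$\Lambda_j$.
There are an integer $M$ and small disjoint balls $B_1,\ldots,B_M$ around $o_1,\ldots,o_M$ with the following property: if $J\in\J_U$ is near $J_*$, every element of $\M^*(J)$ that meets all these balls lies in~$V$.
Otherwise, Gromov compactness would give a limit outside $V$ passing through all the points~$o_j$.
Its image would contain $C$ by unique continuation, contrary to Proposition~\ref{unique_prp}.

Choose $Y_j$ supported in $B_j$ as in Lemma~\ref{move_lmm}.
Identify the structures near $J_*$ with their tangent vectors by the pointwise exponential map.
For $\varepsilon\in\{0,1\}^M$, put
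$$J_\varepsilon=Y_0+\delta\sum_j\varepsilon_jY_j,$$
where $\delta>0$ is small and $Y_0$ vanishes on $U$ and is very close to $-\delta(M-\frac12)Y_1$.
Then $\ell(J_\varepsilon)>0$ if $\varepsilon=(1,\ldots,1)$, and $\ell(J_\varepsilon)<0$ otherwise.

Suppose $\M^*(J)$ is finite with constant signed cardinality on a residual subset of a neighborhood of $J_*$ in~$\J_U$.
We can choose $Y_0$ so that all the $J_\varepsilon$ are regular and lie in this subset. Then
$$\sum_\varepsilon(-1)^{\varepsilon_1+\ldots+\varepsilon_M}\,\#\M^*(J_\varepsilon)=0.$$
A curve outside $V$ misses some ball. If $B_j$ is the first ball it misses, changing $\varepsilon_j$ affects neither the curve nor its sign.
So all such curves cancel in the sum.
By Theorem~\ref{main_thm}, the curves in $V$ contribute~$\pm4$.
This contradiction proves Theorem~\ref{count_thm}.

\section{Obstruction Estimates}\label{est_sec}

\subsection{Estimates on the Necks}

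In this section we prove Proposition~\ref{exp_prp}.
We omit the index $\nu$, work in the normal chart centered at $u(x_0)$, and denote by $C$ constants independent of~$\nu$.
Let $E_\rho$ be the complement in $E$ of the disks $|\zeta_i|<\rho$.

On the $i$-th neck, write $z\zeta=t_i$ and $\zeta=e^{-s-\I\theta}$, and use the cylindrical metric.
If $t_i=0$, we consider only the punctured $\zeta$-disk and put $z=0$. Let
$$\varrho=|z|^{1/2}+|\zeta|^{1/2}.$$
The exponential decay on long cylinders \cite[Lemma~4.7.3]{MS} gives $|du|\le C\varrho$ for $|z|,|\zeta|\le2\rho_0$.
We take $\rho_0$ so small that $C\varrho$ is small there, and put
$$M=|e|+\sup_{E_{\rho_0}}|du|.$$
Note that $M\to0$.

\begin{lmm}\label{neck_lmm}
There are vectors $\tilde v_i$, converging to the vectors $v_i$ of $b'$, such that
$$|du|\le C\big(|z|+M|\zeta|\big),\qquad
\big|\partial_\theta u-\I\tilde v_iz\big|\le C\big(|z|\varrho+M\big)$$
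on the part $|z|,|\zeta|\le\rho_0$ of the $i$-th neck.
\end{lmm}

We use a similarity principle on long cylinders, as is done in~\cite{ES}.
Let $L(w)=2(1-J(w)\I)^{-1}$, so that $LJ=\I L$ and $L(0)=1$.
Differentiating $\partial_su+J(u)\partial_\theta u=0$ shows that $\xi=L(u)\partial_\theta u$ satisfies $|\bpar\xi|\le C\varrho|\xi|$.
Thus, $\bpar\xi=B\xi$ for a complex matrix-valued form $B$ with $|B|\le C\varrho$.

Split a $(0,1)$-form on the neck into its parts on $|\zeta|\ge|z|$ and on $|z|>|\zeta|$.
To the first part apply the Cauchy transform in $\zeta$, normalized to vanish at $\zeta=0$.
Treat the second part in the same way, using~$z$. Since
$$|\zeta|\int_{\C}|w|^{-3/2}|\zeta-w|^{-1}\,dA(w)=C|\zeta|^{1/2},$$
we obtain a right inverse $T$ of $\bpar$ that takes forms bounded by $\varrho$ to functions bounded by~$C\varrho$.
The equation $\Phi=1+T(B\Phi)$ has a solution with $|\Phi-1|\le C\varrho$, by the contraction principle.
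The function $\Phi^{-1}\xi$ is holomorphic, and we write its Laurent expansion as
$$\Phi^{-1}\xi=H_+(z)+H_0+H_-(\zeta),\qquad H_\pm(0)=0.$$

The Cauchy estimates on the two boundary circles give
$$H_+=\I\tilde v_iz+O(|z|^2),\qquad |\tilde v_i|\le C,\qquad |H_-|\le CM|\zeta|,\qquad|H_0|\le CM.$$
The integral of $\partial_\theta u$ over each circle is zero, and $L(u)^{-1}\Phi$ is close to the identity.
Therefore, $|H_0|\le C(|z|+M|\zeta|)$ on each circle.
This proves the first estimate, and integration gives $|u|\le C(|z|+M)$.
The second estimate follows, since $L(u)^{-1}\Phi-1=O(\varrho+M)$.
Passing to the limit in it at fixed $z$ shows that $\tilde v_i\to v_i$.
If $t_i=0$, the term $H_+$ is absent and we take $\tilde v_i=v_i$.

\subsection{The Expansion of the Obstruction, I}

We first show that $M\le C\tau$.
Otherwise, $\tau/M\to0$ along a subsequence.
By Lemma~\ref{neck_lmm} and elliptic regularity, $(u/M,\hat e/M)$ then subconverges on compact subsets of $E-\{x_i\}$ to a solution of $\bpar f=e_\infty$ with $f$ bounded.
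The singularities of $f$ are removable.
Since the $\eta_a$ are independent in $H^1(E,\O_E)$, it follows that $e_\infty=0$ and $f$ is constant.
This contradicts the normalization by~$M$.

Thus, $(u/\tau,\hat e/\tau)$ subconverges to a solution of $\bpar f=e_\infty$ on $E-\{x_i\}$, with $f(x_0)=0$.
The function $f$ is holomorphic on a punctured neighborhood of~$x_i$, and Lemma~\ref{neck_lmm} gives
$$\big|\partial_\theta f-\I\hat t_iv_i/\zeta_i\big|\le C|\zeta_i|^{-1/2}.$$
So $f$ has principal part $\hat t_iv_i/\zeta_i$.
By Stokes' theorem,
$$\lim\frac{\kappa(\omega)}\tau=-\frac1{2\pi\I}\int_Ee_\infty\wedge\omega=\sum_i\textnormal{Res}_{x_i}(f\omega)=\alpha(b',\hat t)(\omega).$$
This is the first claim of Proposition~\ref{exp_prp}.

\subsection{The Expansion of the Obstruction, II}

Suppose now that $\kappa'=0$.
Then $(b',\hat t)\in Z_J$ and $\alpha(b',\hat t)=0$.
Hence $e_\infty=0$, and $u/\tau$ converges to $F_{\hat t}$ smoothly on each~$E_\rho$.

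All the $\hat t_i$ are nonzero, so that $M\le C\tau\le C|z||\zeta|$ on every neck.
By Lemma~\ref{neck_lmm} and the Cauchy-Riemann equation, $du=\tilde v_i\,dz+O(|z|\varrho)$.
Integrating from the circle $|\zeta|=\rho_0$, where $u=O(\tau)$, gives $u=\tilde v_iz+O(|z|\varrho)$.
Since $\tilde v_i\wedge\tilde v_i=0$, the leading term in~\eqref{normal_e} vanishes on the necks:
\begin{equation}\label{cancel_e}
\big|Q(u)\ov{\partial u}\big|\le C|z|^2\varrho.
\end{equation}

Fix $\rho<\rho_0$.
The region of the smoothed domain that contains the ghost and is bounded by the circles $|z_i|=\rho$ is a subset of~$E$.
So $\omega_0$ is holomorphic on it, and Stokes' theorem gives the exact identity
\begin{equation}\label{stokes_e}
\kappa(\omega_0)=\frac1{2\pi\I}\sum_i\oint_{|\zeta_i|=|t_i|/\rho}u\,\omega_0
+\frac1{2\pi\I}\int Q(u)\ov{\partial u}\wedge\omega_0.
\end{equation}
We estimate three contributions to the right-hand side.
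The terms $o(1)$ tend to zero as $\nu\to\infty$ with $\rho$ fixed, and $v_i,a_i$ are the coefficients of~$b'$.

On $|z_i|=\rho$, the map $u$ converges to $v_iz_i+a_iz_i^2+O(\rho^3)$.
Substituting $\zeta_i=t_i/z_i$, we find that the $i$-th boundary term equals
$$t_i\gamma_i\big(v_i+O(\rho)+o(1)\big)+t_i^2\gamma_i'\big(a_i+O(\rho)+o(1)\big).$$
On $E_\rho$, the form $Q(u)\ov{\partial u}/\tau^2$ converges to $N(\ov{F_{\hat t}\wedge dF_{\hat t}})$.
The integral of its product with $\omega_0$ over $E-E_\rho$ is~$O(\rho)$.
On the part $|z|,|\zeta|\le\rho$ of the $i$-th neck, $|\omega_0|\le C(|\gamma_i||\zeta|+|\zeta|^2)$.
By~\eqref{cancel_e}, the integrand in~\eqref{stokes_e} is at most $C\varrho(\tau|\gamma_i|+\tau^2)$ there, and the integral of $\varrho$ is~$O(\rho^{1/2})$.

Let $\nu\to\infty$ and then $\rho\to0$.
If $\widetilde\Theta$ denotes the expression in parentheses in~\eqref{theta_e} at $(b',\hat t)$, we obtain
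$$\kappa(\omega_0)=\sum_{i\le r}t_i\gamma_iv_i+\tau^2\widetilde\Theta+o\big(\tau|\gamma|+\tau^2\big).$$
The first $r$ coordinates of the left-hand side vanish, while those of $v_1,\ldots,v_r$ are linearly independent.
Therefore, $|\gamma|\le C\tau$.
Applying $\pi_P$ now gives
$$\kappa''=\tau^2\Theta(b',\hat t)+o(\tau^2),$$
and completes the proof of Proposition~\ref{exp_prp}.

\section{Proof of Theorem~\ref{genus_thm}}\label{genus_sec}

\subsection{The Local Model}

The construction rests on the fact that interpolation by polynomials in $x,\bar x,y,\bar y$ requires a much lower degree than interpolation by polynomials in~$x,y$.
The notation of this section is independent of the previous ones.

Let $q$ be a large perfect square, $m=q^2$, and $\mu=4q$.
Let $a_1,\ldots,a_m$ be the Gaussian integers with real and imaginary parts in $\{0,\ldots,q-1\}$, and put $a_{m+i}=a_i$.
For small $\sigma_1,\ldots,\sigma_{2m}\in\C$, consider the parametrized lines in $\C^2$
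$$L_i(s)=(a_i+\sigma_is,\ s)\quad\text{if }i\le m,\qquad
L_j(s)=(s,\ a_j+\sigma_js)\quad\text{if }j>m.$$
Fix a linear right inverse $T$ of $\bpar$ on polynomials in $s,\bar s$ that raises degrees by at most one.
For a polynomial $P$ in $x,\bar x,y,\bar y$ of degree less than~$\mu$, put
$$\alpha=P_{\bar x}\,d\bar x,\qquad
W_i=T(L_i^*\alpha)\quad(i\le m),\qquad
W_j=L_j^*P-T\big(L_j^*(P_{\bar y}\,d\bar y)\big)\quad(j>m).$$
Then $\bpar W_i=L_i^*\alpha$ and $\deg W_i<\mu$ for all~$i$.

Consider the linear map sending $P$ to the $m^2$ values of $W_j-W_i$ at the points $L_i\cap L_j$ with $i\le m<j$.
If all the $\sigma_i$ vanish, these values are $P(a_i,a_j)$.
The points $(a_i,a_j)$ form a grid of side $q$ in~$\R^4$, and $4(q-1)<\mu$.
So the map is surjective by Lagrange interpolation, and it remains so for small~$\sigma_i$.

Choose general small $\sigma_i$ and general $c_i\in\C$.
By the above, there is $P$ such that the $2m$ embedded surfaces
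\begin{equation}\label{discs_e}
s\mapsto\big(L_i(s),\ c_is^\mu+W_i(s)\big)\in\C^2\times\C
\end{equation}
intersect over each of these $m^2$ points.
No three of the lines are concurrent.
So the only singularities of the union are double points with distinct tangent planes; let $g\ge m^2$ be their number.
The surfaces are holomorphic for the almost complex structure $J_\alpha$ whose $(1,0)$-forms are $dx$, $dy$, and $dw-\alpha$.

Apply the dilation $(x,y,w)\mapsto(tx,ty,t^\mu w)$, with $t\to0^+$.
The coefficient of $\alpha$ has degree at most $\mu-2$.
The transformed structures therefore converge to the standard one in $C^\infty$ on compact sets.
After reparametrization, the surfaces~\eqref{discs_e} converge in $C^\infty$ to the branches
$$(\sigma_is,\ s,\ c_is^\mu)\quad(i\le m),\qquad (s,\ \sigma_js,\ c_js^\mu)\quad(j>m)$$
of an algebraic curve~$C_0$, and all $g$ double points tend to the origin.

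The curve $C_0$ is the cone over $2m$ general points of the weighted projective plane $\P(1,1,\mu)$.
The space of polynomials of weighted degree $e$ has dimension at least $e^2/(2\mu)$.
For $e\ge4q^{3/2}$, this is at least $2m$, and the general points impose independent conditions.
So the coordinate ring of $C_0$ agrees with its normalization in these degrees, and
\begin{equation}\label{delta_e}
\delta(C_0,0)\le 2m\cdot4q^{3/2}=8q^{7/2}\le8g^{7/8}.
\end{equation}

\subsection{The Global Construction}

Let $\P^1\to\P^3$ be a general map of large degree whose jets of high order at $2m$ points are those of the branches of~$C_0$.
Its image $C$ is smooth except at one point~$p$.
The germ $(C,p)$ is carried to $(C_0,0)$ by a holomorphic change of coordinates.
Indeed, the differences of the two parametrizations vanish to so high an order that they are restrictions to $C_0$ of functions vanishing to second order at~$0$.
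Thus, $p_a(C)=\delta(C_0,0)$, which is bounded by~\eqref{delta_e}.

Let $O$ be any neighborhood of~$C$.
Near $p$, replace $J_0$ and $C$ by the dilated structure and surfaces, and interpolate with cutoff functions on a fixed shell contained in~$O$.
The resulting error in the Cauchy-Riemann equation is supported on an embedded part of the curve and tends to zero in $C^\infty$ as $t\to0$.
It is removed by an equally small change of the almost complex structure.
We obtain a pseudoholomorphic sphere with $g$ nodes.

Smooth these nodes by the gluing theorem, using an obstruction space supported on an embedded disk away from them.
For small gluing parameters, the result is an embedded surface of genus~$g$, since the branches at each node have distinct tangent lines.
The inhomogeneous term is arbitrarily small and is absorbed into the almost complex structure in the same way.
Thus, there are embedded genus-$g$ curves arbitrarily close to $C$ that are holomorphic for structures arbitrarily close to $J_0$ and equal to it outside a compact subset of~$O$.

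Finally, choose projective transformations tending to the identity that move $C$ to curves $C_\nu$ disjoint from $C$ and from each other.
Choose pairwise disjoint neighborhoods $O_\nu$ of the~$C_\nu$ that miss~$C$.
Perform the construction in each $O_\nu$, producing a curve within $1/\nu$ of $C_\nu$ and a structure $J_\nu$ with $\|J_\nu-J_0\|_{C^\nu}\le2^{-\nu}\epsilon$.
The structure
$$J=J_0+\sum_\nu(J_\nu-J_0)$$
is smooth, is arbitrarily close to $J_0$ for a suitable $\epsilon$ and starting index, and agrees with $J_0$ to infinite order along~$C$.
All the constructed curves are $J$-holomorphic and converge to~$C$.
This proves Theorem~\ref{genus_thm}.

\end{document}
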